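\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{hyperref}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\X{\mathcal{X}}
\def\Ham{{\rm Ham}}
\def\tHam{\widetilde{\rm Ham}}
\def\Cal{{\rm Cal}}
\def\Conf{{\rm Conf}}
\def\area{{\rm area}}
\def\orho{\overline{\rho}}
\def\sskip{\vspace{4pt}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title{CALABI QUASIMORPHISMS OF SURFACES AS WINDING NUMBERS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calabi quasimorphisms on the group of Hamiltonian diffeomorphisms of the sphere have so far relied on Floer theory or on generating functions, whereas soft constructions exist in positive genus. We give a soft construction on the sphere: the quasimorphism is the asymptotic winding number of one explicit integral. The same method attaches a quasimorphism with Lagrangian control and small defect to every monotone link on a closed surface. This includes positive genus, where link spectral invariants fail to be quasimorphisms. Our quasimorphisms are bounded by the $L^2$ length of isotopies and differ from the spectral ones. On the sphere, we identify them with limits of Gambaudo--Ghys quasimorphisms defined by flat metrics with a growing number of cone points.
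\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Calabi quasimorphisms} Let $(\Sigma,\omega)$ be a closed connected surface of genus $g$ with an area form of total area $1$. A {\em Hamiltonian} is a smooth function $H$ on $[0,1]\times\Sigma$. We denote by $X_t$ the vector field such that $\iota_{X_t}\omega=dH_t$, by $\phi_H^t$ its flow, and by $\Ham(\Sigma)$ the group of all maps $\phi_H^1$. We set
\begin{equation}
\Cal(H)\coloneqq\int_0^1\!\!\int_\Sigma H_t\,\omega\,dt,
\end{equation}
and we say that $H$ is {\em normalized} if each $H_t$ has zero mean.

A function $\mu\colon\Ham(\Sigma)\to\RR$ is a {\em homogeneous quasimorphism} if $\mu(\phi^m)=m\mu(\phi)$ for all $m\in\ZZ$, and if its {\em defect} $\sup|\mu(\phi\psi)-\mu(\phi)-\mu(\psi)|$ is finite. It is {\em Calabi on an open set $U$} if $\mu(\phi_H^1)=\Cal(H)$ whenever $H$ has compact support in $[0,1]\times U$. It is a {\em Calabi quasimorphism} if this holds for every $U$ that is disjoint from its image under some element of $\Ham(\Sigma)$. The known constructions are of two kinds.

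\subsubsection*{Floer theory and generating functions} Entov--Polterovich obtained a Calabi quasimorphism on $S^2$ from the spectral invariants of Floer homology~\cite{EP}. Ben Simon showed that Givental's nonlinear Maslov index also provides one~\cite{Giv,Ben}. Later, Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith attached spectral invariants to monotone Lagrangian links on any surface~\cite{CG1} (see also~\cite{PS1}). On the sphere, these invariants yield quasimorphisms whose defect tends to $0$ as the number of circles grows. This estimate is the main input in the extension of the Calabi homomorphism to area-preserving homeomorphisms~\cite{CG2}. In positive genus, Mak--Trifa showed that the quasimorphism property fails, and they proved a substitute for maps supported in a disc~\cite{MT}.

\subsubsection*{Soft constructions} One can also produce quasimorphisms by averaging rotation numbers or invariants of braids, with no use of holomorphic curves or of critical point theory~\cite{GG1,Ghy,She}. In this way, Py constructed Calabi quasimorphisms on all surfaces of positive genus~\cite{Py1,Py2}. His constructions use the fundamental group of the surface. On the sphere, the soft quasimorphism of Py and Shelukhin restricts on small discs to a combination of the Calabi and Ruelle invariants~\cite{Py1,She}.

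\sskip

\noindent{\em The remaining cases.} The problem of finding soft Calabi quasimorphisms (see~\cite[\S1.1]{She}) was thus solved for every closed orientable surface but one. We address two questions. {\em Is there a soft Calabi quasimorphism on the sphere? Is every monotone link in positive genus controlled by a quasimorphism of small defect?} We answer both positively with a single construction. Its ingredients are prequantization, Hodge theory on a Riemann surface, and linear algebra.

\subsection{A formula on the sphere} Let $S^2$ be the round sphere of area $1$, and let $H$ be a normalized Hamiltonian defined for all $t\in\RR$ and $1$-periodic in $t$. For $z\in S^2$, we compose $d\phi_H^t$ with the parallel transport from $\phi^t_H(z)$ back to $z$ along the trajectory. This gives an $\RR$-linear endomorphism of the complex line $T_zS^2$. We denote by $a_t(z)\in\CC$ its $\CC$-linear part, and we set
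\begin{equation}\label{for:A}
A_H(t)\coloneqq\int_{S^2}a_t(z)\,\exp\left(-4\pi i\int_0^tH_s(\phi_H^s(z))\,ds\right)\omega(z).
\end{equation}

\begin{theorem}\label{th:sphere}
We have $|A_H(t)|\geq1$ for all $t$. Let $\arg A_H$ be the continuous argument that vanishes at $t=0$. Then the limit
\begin{equation}\label{for:mu}
\mu(\phi_H^1)\coloneqq\lim_{m\to\infty}\frac{\arg A_H(m)}{4\pi m}
\end{equation}
exists and depends only on $\phi_H^1$. The function $\mu$ is a Calabi quasimorphism on $\Ham(S^2)$ of defect at most $1/4$. The $m$-th term of the sequence differs from its limit by at most $1/(8m)$.
\end{theorem}

The order of the operations in~\eqref{for:mu} matters. Taking the argument first and integrating afterwards is, up to normalization, the construction of Py mentioned above, in which the Ruelle invariant appears.

\subsection{Prequantum bundles and Lagrangian links} Let $k$ be a positive integer. A {\em prequantum bundle of degree $k$} is a Hermitian line bundle $L\to\Sigma$ with a unitary connection $\nabla$ of curvature $-2\pi ik\,\omega$. Such bundles exist, and two of them differ by a flat bundle. Throughout the text we write
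\begin{equation}
p\coloneqq k+g-1 .
\end{equation}

\begin{theorem}\label{th:main}
If $p\geq1$, then each prequantum bundle $L$ of degree $k$ determines a homogeneous quasimorphism $\mu_L$ on $\Ham(\Sigma)$ with the following properties.
\begin{enumerate}
\item Its defect is at most $1/(2k)$.
\item It is Calabi on every open disc of area at most $1/k$.
\item Let $C_1,\ldots,C_p$ be disjoint embedded circles along which $L$ has trivial holonomy. If $H_t$ takes a constant value $c_j(t)$ on $C_j$ for all $j$ and $t$, then
\begin{equation}\label{for:control}
\mu_L(\phi_H^1)=\Cal(H)-\frac1p\sum_{j=1}^p\int_0^1c_j(t)\,dt .
\end{equation}
\end{enumerate}
\end{theorem}

Theorem~\ref{th:sphere} corresponds to $L=TS^2$. Identity~\eqref{for:control} is called {\em Lagrangian control} in~\cite{CG1}. A {\em monotone link} is a non-empty finite union of disjoint embedded circles whose complementary regions are planar and all have the same area. This is the case $\eta=0$ of the definition in~\cite{CG1}, and we do not treat $\eta>0$.

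\begin{corollary}\label{cor:link}
For every monotone link with $k$ complementary regions, on a surface of any genus, there is a homogeneous quasimorphism of defect at most $1/(2k)$ that is Calabi on the discs of area at most $1/k$ and satisfies~\eqref{for:control} for the circles of the link.
\end{corollary}

To our knowledge, no such quasimorphisms were available for $g\geq1$. Two further features of the link quasimorphisms of the sphere follow formally, now in all genera. First, $\Ham(\Sigma)$ is perfect~\cite{Ban}, so property (1) gives the Weyl law $\mu_L(\phi)=O(1/k)$ for each fixed $\phi$. Second, a homogeneous quasimorphism that vanishes on all discs of small area is $C^0$-continuous~\cite[Theorem~1.7]{EPP}. By property (2), this applies to all the differences $\mu_L-\mu_{L'}$.

\subsection{Comparison with spectral invariants} We set
\begin{equation}
\zeta_L(H)\coloneqq\Cal(H)-\mu_L(\phi_H^1).
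\end{equation}
This function plays the role of a homogenized spectral invariant. We also fix a Riemannian metric on $\Sigma$ with area form $\omega$.

\begin{theorem}\label{th:compare} Let $L$ be as in Theorem~\ref{th:main}.
\begin{enumerate}
\item There is a constant $C$ such that $|\mu_L(\phi_H^1)|\leq C\int_0^1\|X_t\|_{L^2}\,dt$ for all $H$.
\item There are Hamiltonians $H\leq K$ such that $\zeta_L(H)>\zeta_L(K)$.
\end{enumerate}
\end{theorem}

The integral in (1) is the length of the isotopy for the metric of ideal hydrodynamics. Homogenized spectral invariants are monotone in $H$~\cite{EP,CG1}. Hence (2) shows that our quasimorphisms on the sphere are neither that of Entov--Polterovich nor the link quasimorphisms. We do not claim that the non-uniqueness of Calabi quasimorphisms is new: one may add to any of them a quasimorphism that vanishes on the stabilizer of an equator, and such quasimorphisms were found by Jia--Webb~\cite{JW} (see also~\cite{PS2} for the Hofer geometry of equators).

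\subsection{Flat spheres with many cone points} Let $k\geq2$, and let $\Gamma_n$ be the mapping class group of the sphere with $n>k$ unordered marked points. Consider the rank one local system with holonomy $e^{2\pi ik/n}$ around each point. Its first cohomology carries a Hermitian form of signature $(k-1,n-k-1)$, and $\Gamma_n$ acts on it projectively~\cite{DM}. For $k=2$, this is Thurston's area form for convex polyhedra with $n$ vertices of curvature $4\pi/n$~\cite{Thu}.

The rotation number of this action is a homogeneous quasimorphism on $\Gamma_n$. Averaging it over the trajectories of $n$ random points, as in Gambaudo--Ghys~\cite{GG1,GG2}, gives a homogeneous quasimorphism $\mathcal G_{n,k}$ on $\Ham(S^2)$. The definitions and normalizations are given in Section~\ref{sec:flat}.

\begin{theorem}\label{th:flat}
Let $L$ be the prequantum bundle of degree $k\geq2$ on $S^2$. For all $\phi\in\Ham(S^2)$, we have
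\begin{equation}
\lim_{n\to\infty}\mathcal G_{n,k}(\phi)=-k(k-1)\,\mu_L(\phi).
\end{equation}
\end{theorem}

In particular, the Calabi quasimorphism of Theorem~\ref{th:sphere} can be defined in terms of braids alone. The approximation of a metric of constant curvature by flat metrics with many angles close to $2\pi$ is also used, together with their area form, in Sauvaget's study of Weil--Petersson volumes~\cite{Sau}.

\section{Construction of $\mu_L$}\label{sec:construction}

This section defines $\mu_L$ and bounds its defect. The geometric input is Proposition~\ref{pr:index}, whose proof is postponed to Section~\ref{sec:forms}.

We use the following facts from~\cite[Chapter~2]{Cal}. If a real function $\rho$ on a group has defect at most $D$, then $\orho(a)\coloneqq\lim\rho(a^m)/m$ is a homogeneous quasimorphism of defect at most $2D$, and $|\rho-\orho|\leq D$. A homogeneous quasimorphism is additive on commuting elements.

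\subsection{Hermitian spaces of finite index} Let $Z$ be a complex vector space with a Hermitian form $h$, linear in the first variable.

\begin{definition}
The space $(Z,h)$ has {\em index $p$} if it contains a positive definite subspace of dimension $p$ whose orthogonal is negative definite. In this case, we denote by $\X$ the set of all positive definite subspaces of dimension $p$. A {\em frame} is a basis of an element of $\X$.
\end{definition}

A subspace on which $h\geq0$ meets a negative definite subspace trivially, so its dimension is at most $p$. It follows that $W^\perp$ is negative definite for every $W\in\X$. Thus the Gram matrix $(h(e_a,f_b))_{a,b}$ of two frames $e$ and $f$ is invertible. We denote its determinant by $\langle e,f\rangle$.

Let $e^0,e^1,e^2$ be frames of $W_0,W_1,W_2\in\X$, and let $G_{jl}$ be the Gram matrix of $e^j$ and $e^l$. We set
\begin{equation}
T\coloneqq G_{00}\,G_{20}^{-1}\,G_{21}\,G_{01}^{-1}.
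\end{equation}
A change of frames replaces $T$ by a conjugate matrix. The next lemma is a form of the classical bound on the K\"ahler cocycle of a Hermitian symmetric space~\cite{GW,DT}. We refer to~\cite{DLP} for the infinite-dimensional spaces, and to~\cite{She} for the general passage from such cocycles to quasimorphisms.

\begin{lemma}\label{lem:cocycle}
The eigenvalues of $T$ have positive real part. Let $2\pi\,c(W_0,W_1,W_2)$ be the sum of their principal arguments. Then $|c|\leq p/4$, and $c$ is a continuous function of the matrices $G_{jl}$. Moreover, $c$ is an alternating cocycle on $\X$, invariant under the isometries of $h$.
\end{lemma}

\begin{proof}
We may assume that $e^0$ is orthonormal and that $e^j_a=e^0_a+n^j_a$ with $n^j_a\in W_0^\perp$ for $j=1,2$. Then $T=G_{21}$. Let $v\in\CC^p$ be a unit row vector, and put $n^j=\sum v_an^j_a$. As $W_j$ is positive definite, we have $|h(n^j,n^j)|<1$. The Cauchy--Schwarz inequality in $W_0^\perp$ gives
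$$|vTv^*-1|=|h(n^2,n^1)|<1 .$$
This proves the assertion on the eigenvalues, the bound, and the continuity. Invariance is clear.

The determinant of $T$ is a positive multiple of $\langle e^2,e^1\rangle\langle e^1,e^0\rangle/\langle e^2,e^0\rangle$. Hence $c$ is an alternating cocycle modulo $\ZZ$. The frames $e^0+sn^j$, for $s\in[0,1]$, deform any tuple of elements of $\X$ to a constant tuple, on which $c$ vanishes. By continuity, the identities hold in $\RR$.
\end{proof}

For a path $(z_t)_{t\in[0,1]}$ in $\CC^*$, we denote by $w(z_t)$ the variation of its argument divided by $2\pi$. If the three frames depend on $t$, with continuous Gram matrices, then the expression of $\det T$ gives
\begin{equation}\label{for:three}
w\langle e^2_t,e^1_t\rangle+w\langle e^1_t,e^0_t\rangle-w\langle e^2_t,e^0_t\rangle=c|_{t=1}-c|_{t=0}.
\end{equation}
In particular, if $e$ and $f$ are fixed frames and $u_t$ is a path of frames, then
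\begin{equation}\label{for:change}
\big|w\langle u_t,e\rangle-w\langle u_t,f\rangle\big|\leq p/2 .
\end{equation}

\subsection{The action of Hamiltonians} Let $L$ be a prequantum bundle of degree $k$. For smooth $1$-forms with values in $L$, we set
\begin{equation}
h(\alpha,\beta)\coloneqq i\int_\Sigma\alpha\wedge\overline\beta,\qquad Z\coloneqq\{\alpha\in\Omega^1(\Sigma,L)\text{ such that }d_\nabla\alpha=0\},
\end{equation}
where $L\otimes\overline L$ is trivialized by the metric. If $J$ is a complex structure compatible with the orientation, then we denote by $V_J\subset Z$ the subspace of forms of type $(1,0)$.

\begin{proposition}\label{pr:index}
For all $g\geq0$ and $k\geq1$, the space $(Z,h)$ has index $p$, and $V_J\in\X$.
\end{proposition}

Hamiltonians form a group under $(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}$, and $\Cal$ is a homomorphism on this group. We lift $\phi^t_H$ to an automorphism $\widehat\phi^t_H$ of $L$. On the fiber at $z$, it is the parallel transport along the trajectory of $z$, multiplied by
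$$\exp\left(2\pi ik\int_0^tH_s(\phi_H^s(z))\,ds\right).$$
We recall the standard properties of this lift~\cite{Kos} (see also~\cite{Py1}). It preserves the metric and the connection, and $\widehat\phi^t_{H\#K}=\widehat\phi^t_H\widehat\phi^t_K$. If $H$ is normalized, then $\widehat\phi^1_H$ depends only on the class of the path $(\phi^t_H)$ in the universal cover $\tHam(\Sigma)$.

We denote by $U_H^t$ the push-forward of $L$-valued forms by $\widehat\phi_H^t$. It is an isometry of $(Z,h)$, and it maps $V_J$ to $V_{(\phi_H^t)_*J}$. By Cartan's formula, if $\alpha\in Z$, then $\alpha_t=U^t_H\alpha$ satisfies
\begin{equation}\label{for:cartan}
\partial_t\alpha_t=2\pi ik\,H_t\alpha_t-\nabla(\iota_{X_t}\alpha_t).
\end{equation}

\subsection{Winding numbers} We assume from now on that $p\geq1$, except in Section~\ref{ssec:signature}. If $e$ is a frame of $W\in\X$, then we set
\begin{equation}
\rho_W(H)\coloneqq w\langle U_H^te,e\rangle .
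\end{equation}
Formula~\eqref{for:three} for the frames $(e,\,U_H^te,\,U^t_HU^t_Ke)$ reads
\begin{equation}\label{for:defect}
\rho_W(H)+\rho_W(K)-\rho_W(H\#K)=c\left(W,\,U^1_HW,\,U^1_HU^1_KW\right).
\end{equation}
Thus $\rho_W$ has defect at most $p/4$. Let $f$ be a frame of another element $W'\in\X$. The number $w\langle U^t_He,f\rangle$ is within $p/2$ of $\rho_W(H)$ by~\eqref{for:change}. It is also within $p/2$ of $\rho_{W'}(H)$, by~\eqref{for:three} for the frames $(f,\,U^t_Hf,\,U^t_He)$. Therefore the homogenization $\orho$ of $\rho_W$ does not depend on $W$.

Adding a function $b(t)$ to $H$ adds $kp\int_0^1b$ to $\rho_W(H)$ and to $\orho(H)$. Hence
\begin{equation}\label{for:def}
\mu_L(\phi_H^1)\coloneqq\Cal(H)-\frac{\orho(H)}{kp}
\end{equation}
is unchanged if we normalize $H$. Along a homotopy of normalized Hamiltonians with a fixed time-one map, the path $\langle U^t_He,e\rangle$ has fixed endpoints and avoids $0$. So $\rho_W$ defines a function on $\tHam(\Sigma)$. The kernel of $\tHam(\Sigma)\to\Ham(\Sigma)$ is central, of order $2$ for the sphere and trivial otherwise~\cite[\S7.2]{Pol}. It follows that~\eqref{for:def} depends only on $\phi^1_H$.

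We have defined a homogeneous quasimorphism on $\Ham(\Sigma)$ of defect at most $(p/2)/(kp)=1/(2k)$, which proves Theorem~\ref{th:main}(1). Note that $\zeta_L=\orho/(kp)$.

\section{Closed forms with values in a prequantum bundle}\label{sec:forms}

Here we prove Proposition~\ref{pr:index}. We then show that a maximal positive subspace can be moved off any small disc (Proposition~\ref{pr:disc}), which is the source of the Calabi property.

\subsection{Signature of $h$}\label{ssec:signature} For a section $f$ of $L$ and an $L$-valued $1$-form $\beta$, Stokes' formula gives
\begin{equation}\label{for:stokes}
h(\beta,\nabla f)=i\int_\Sigma\overline f\,d_\nabla\beta .
\end{equation}
In particular, $Z$ is orthogonal to all the forms $\nabla f$, and $h(\nabla f_1,\nabla f_2)=2\pi k\int f_1\overline{f_2}\,\omega$. Thus, for $\alpha_1,\alpha_2\in Z$, we have
\begin{equation}\label{for:pyth}
h(\alpha_1,\alpha_2)=h(\alpha_1-\nabla f_1,\alpha_2-\nabla f_2)-2\pi k\int_\Sigma f_1\overline{f_2}\,\omega .
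\end{equation}

\begin{proof}[Proof of Proposition~\ref{pr:index}]
The forms of types $(1,0)$ and $(0,1)$ are orthogonal to each other. The form $h$ is positive definite on the former and negative definite on the latter. The operator $\nabla^{0,1}$ makes $L$ a holomorphic bundle of degree $k>0$, and $V_J=H^0(\Sigma,K_\Sigma\otimes L)$. This space has dimension $p$ by the Riemann--Roch theorem.

The operator $\nabla^{1,0}\colon\Omega^0(L)\to\Omega^{1,0}(L)$ is elliptic. By~\eqref{for:stokes}, the kernel of its adjoint is $V_J$, so its image is the orthogonal of $V_J$ in $\Omega^{1,0}(L)$. Now let $\alpha\in Z$ be orthogonal to $V_J$. Then $\alpha^{1,0}=\nabla^{1,0}f$ for a smooth section $f$, and $\beta=\alpha-\nabla f$ has type $(0,1)$. By~\eqref{for:pyth}, we have
\begin{equation}\label{for:neg}
h(\alpha,\alpha)=h(\beta,\beta)-2\pi k\int_\Sigma|f|^2\omega .
\end{equation}
Both terms are non-positive, and they vanish together only if $\alpha=0$.
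\end{proof}

\begin{lemma}\label{lem:small}
Let $D\subset\Sigma$ be a smooth closed disc of area less than $1/k$. If $\alpha\in Z$ is supported in the interior of $D$, then $h(\alpha,\alpha)\leq0$.
\end{lemma}

\begin{proof}
The disc $(D,k\omega)$ has an area-preserving embedding in a sphere of area $1$. Let $L_1$ be the prequantum bundle of degree $1$ on this sphere. The restrictions of $L$ and $L_1$ to $D$ have the same curvature, so they are isomorphic as Hermitian bundles with connection. Hence $\alpha$ extends by zero to a closed form with values in $L_1$, with the same value of $h$. For $(g,k)=(0,1)$ we have $p=0$, so $h$ is negative definite by Proposition~\ref{pr:index}.
\end{proof}

\subsection{Cutting along a circle} Let $C\subset\Sigma$ be an embedded circle. A neighborhood $N$ of $C$ has coordinates $(x,\theta)\in\,]-\epsilon,\epsilon[\,\times\RR/\ZZ$ and a unitary trivialization of $L$ in which
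\begin{equation}\label{for:model}
C=\{x=0\},\qquad\omega=dx\wedge d\theta,\qquad\nabla=d-2\pi i(kx+\tau)\,d\theta .
\end{equation}
Here $e^{2\pi i\tau}$ is the holonomy along $C$. As in \'Sniatycki's treatment of Bohr--Sommerfeld leaves~\cite{Sni}, we use the fact that $\nabla_{\partial_\theta}$ is invertible on a circle with non-trivial holonomy.

We assume that $\tau\notin\ZZ$, and we shrink $N$ so that $kx+\tau$ is never an integer. For each $\alpha\in Z$, there is a unique smooth section $f$ over $N$ such that $\nabla_{\partial_\theta}f=\alpha(\partial_\theta)$. In other words, $\alpha-\nabla f$ is a multiple of $dx$. If $\chi=\chi(x)$ is a smooth function with values in $[0,1]$ and compact support in $N$, then we set
$$\alpha_\chi\coloneqq\chi\alpha+f\,d\chi .$$
This form depends linearly on $\alpha$.

\begin{lemma}\label{lem:cut}
The form $\alpha_\chi$ belongs to $Z$, and we have
\begin{equation}
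h(\alpha_\chi,\alpha_\chi)=-2\pi k\int_N\chi^2|f|^2\omega,\qquad h(\alpha-\alpha_\chi,\alpha-\alpha_\chi)\geq h(\alpha,\alpha).
\end{equation}
\end{lemma}

\begin{proof}
We have $d_\nabla\alpha_\chi=d\chi\wedge(\alpha-\nabla f)=0$. The form $\alpha_\chi-\nabla(\chi f)=\chi(\alpha-\nabla f)$ is a multiple of $dx$, and $h$ vanishes on pairs of such forms. If $\widetilde\chi$ is another cut-off function, then~\eqref{for:pyth} gives
$$h(\alpha_\chi,\alpha_{\widetilde\chi})=-2\pi k\int_N\chi\widetilde\chi\,|f|^2\omega .$$
The case $\widetilde\chi=\chi$ is the first assertion. If $\widetilde\chi=1$ near the support of $\chi$, then the left-hand side equals $h(\alpha_\chi,\alpha)$. Therefore
\begin{equation*}
h(\alpha-\alpha_\chi,\alpha-\alpha_\chi)=h(\alpha,\alpha)+2\pi k\int_N(2\chi-\chi^2)|f|^2\omega\geq h(\alpha,\alpha).\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{pr:disc}
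If $D$ is a smooth closed disc of area less than $1/k$, then there exists $W\in\X$ whose elements all vanish on $D$.
\end{proposition}

\begin{proof}
The holonomy along $\partial D$ is $\exp(2\pi ik\,\area(D))\neq1$. We apply Lemma~\ref{lem:cut} to $C=\partial D$, with $\chi=1$ near $C$. For $\alpha\in V_J$, the form $\alpha-\alpha_\chi$ vanishes near $C$. So it is a sum $\alpha^{\rm in}+\alpha^{\rm out}$ of two elements of $Z$, supported inside and outside $D$ respectively. These two forms are orthogonal, and Lemmas~\ref{lem:small} and~\ref{lem:cut} give
$$h(\alpha^{\rm out},\alpha^{\rm out})\geq h(\alpha-\alpha_\chi,\alpha-\alpha_\chi)\geq h(\alpha,\alpha).$$
Thus the linear map $\alpha\mapsto\alpha^{\rm out}$ is injective on $V_J$, and its image $W$ is positive definite.
\end{proof}

\section{Values on discs and links}\label{sec:values}

We can now finish the proofs of Theorem~\ref{th:main}, Corollary~\ref{cor:link} and Theorem~\ref{th:sphere}. Each time, we compute $\orho$ with a well-chosen element of $\X$.

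\subsection{Small discs} Let $H$ have compact support in an open disc of area at most $1/k$. Then it is supported in the interior of a smooth closed disc $D$ of area less than $1/k$. Let $W$ be given by Proposition~\ref{pr:disc}. The automorphism $\widehat\phi^t_H$ is the identity outside $D$, so $U^t_H$ fixes $W$ pointwise and $\rho_W(H)=0$. The same holds for the powers of $H$. Hence $\orho(H)=0$, which is Theorem~\ref{th:main}(2).

\subsection{Circles with trivial holonomy} We keep the notation of Theorem~\ref{th:main}(3). We choose disjoint neighborhoods of the circles $C_j$, each described by~\eqref{for:model} with $\tau=0$. The constant section $1$ is then parallel along $C_j$, and we set
$$\ell_j(\alpha)\coloneqq\int_{C_j}\alpha .$$
The flow of $H$ preserves $C_j$, and its lift multiplies the parallel section by $\exp(2\pi ik\int_0^tc_j)$. Therefore
\begin{equation}\label{for:period}
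\ell_j(U_H^t\alpha)=\exp\left(2\pi ik\int_0^tc_j(s)\,ds\right)\ell_j(\alpha).
\end{equation}

Next, we approximate these linear forms by a frame. Let $b\geq0$ be a smooth even function supported in $[-1,1]$, with $b(0)>0$ and integral $1$. For small $\delta>0$, we define near $C_j$
$$b_\delta(x)=\frac1\delta\,b\left(\frac x\delta\right),\qquad u_\delta(x)=2\pi k\int_{-\infty}^xy\,b_\delta(y)\,dy,\qquad e^\delta_j=u_\delta\,d\theta+i\,b_\delta\,dx .$$
The function $u_\delta$ is supported in $[-\delta,\delta]$ and is $O(\delta)$. It is non-positive, and $u_\delta(0)<0$. We extend $e^\delta_j$ by zero. A direct computation gives
$$d_\nabla e_j^\delta=(u_\delta'-2\pi kx\,b_\delta)\,\omega=0,\qquad h(e_j^\delta,e_j^\delta)=-2\int u_\delta b_\delta\,dx>0 .$$
These $p$ forms have disjoint supports, so $e^\delta=(e^\delta_1,\ldots,e^\delta_p)$ is a frame. For $\alpha=\alpha_xdx+\alpha_\theta d\theta$, we have
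$$h(\alpha,e^\delta_j)=\int(i\,u_\delta\alpha_x-b_\delta\alpha_\theta)\,\omega\ \underset{\delta\to0}{\longrightarrow}\ -\ell_j(\alpha),$$
uniformly on $C^1$-bounded sets of forms.

We fix one of these frames, $e=e^{\delta_0}$, and we denote its span by $W$. The matrix $(\ell_j(e_a))$ is $u_{\delta_0}(0)$ times the identity. By~\eqref{for:period}, we have, uniformly in $t$,
$$\langle U^t_He,e^\delta\rangle\ \underset{\delta\to0}{\longrightarrow}\ |u_{\delta_0}(0)|^p\exp\bigg(2\pi ik\sum_{j=1}^p\int_0^tc_j(s)\,ds\bigg).$$
The limit never vanishes, so the winding numbers converge. Then~\eqref{for:change} gives
$$\bigg|\rho_W(H)-k\sum_{j=1}^p\int_0^1c_j(t)\,dt\bigg|\leq\frac p2 .$$
The $m$-th power of $H$ equals $m\,c_j(t)$ on $C_j$. We apply the last inequality to it, divide by $m$, and let $m$ go to infinity. This gives $\orho(H)=k\sum_j\int_0^1c_j$, which completes the proof of Theorem~\ref{th:main}.

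\begin{proof}[Proof of Corollary~\ref{cor:link}]
Let $C$ be a monotone link with $q$ circles and $k$ regions. The regions are planar, so $2k-2q=2-2g$, that is, $q=p$. Let $L_0$ be any prequantum bundle of degree $k$. Its holonomy is a character of $H_1(C,\ZZ)$. The kernel of $H_1(C,\ZZ)\to H_1(\Sigma,\ZZ)$ is generated by the boundaries of the regions. Each region has area $1/k$, so the character is trivial on this kernel. As $U(1)$ is divisible, the character is the restriction of the holonomy of a flat unitary line bundle $F$ on $\Sigma$. Theorem~\ref{th:main} applies to $L=L_0\otimes F^{-1}$.
\end{proof}

\subsection{The tangent bundle of the sphere} With its Levi-Civita connection, $L=TS^2$ is a prequantum bundle of degree $2$, and $p=1$. Let $e$ be the identity of $TS^2$, seen as an $L$-valued $1$-form. It has type $(1,0)$ for the round complex structure $J$, and it is closed because the connection is torsion-free. Thus it spans $V_J$.

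The form $(U^t_H)^{-1}e$ is the endomorphism $(\widehat\phi^t_H)^{-1}\circ d\phi_H^t$. Its $\CC$-linear part is the integrand of~\eqref{for:A}. As $i\,e\wedge\overline e=2\omega$, we obtain
$$h(U^t_He,e)=\overline{h\big((U_H^t)^{-1}e,e\big)}=\overline{A_H(t)}\,h(e,e).$$
So $U_H^te=\overline{A_H(t)}\,e+n_t$ with $n_t\in V_J^\perp$. Since $U^t_H$ is an isometry and $h(n_t,n_t)\leq0$, we have $|A_H(t)|\geq1$.

Let $a\in\tHam(S^2)$ be the class of $(\phi^t_H)_{t\in[0,1]}$. Its $m$-th power is represented by $(\phi^t_H)_{t\in[0,m]}$, so $\rho_{V_J}(a^m)=-\arg A_H(m)/2\pi$. Moreover, $\orho(a^m)=-2m\,\mu_L(\phi^1_H)$ and $|\rho_{V_J}-\orho|\leq1/4$. This proves that the limit~\eqref{for:mu} is $\mu_L(\phi^1_H)$, with the stated error.

\sskip

It remains to pass from discs to displaceable sets. Let $U$ be open, let $\psi\in\Ham(S^2)$ satisfy $\psi(U)\cap U=\emptyset$, and let $H$ have compact support in $U$. We choose a compact subsurface $S\subset U$ whose interior contains the support of all the $H_t$.

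Let $S'$ be a component of $S$. Then $\psi(S')$ lies in a component $D$ of $S^2\setminus S'$. The closed disc $S^2\setminus D$ avoids $\psi(S')$, so it lies in $\psi(D')$ for a component $D'$ of $S^2\setminus S'$. Thus $\area(D)+\area(D')>1$, and one of these two open discs has area larger than $1/2$. Its complement is a closed disc of area less than $1/2$, which contains $S'$ and is bounded by a component of $\partial S'$.

The discs obtained in this way from two components of $S$ have disjoint boundaries and cannot cover the sphere. So they are nested or disjoint. Keeping the maximal ones, we write $H$ as a product of commuting Hamiltonians, each supported in a disc of area less than $1/2$. Theorem~\ref{th:main}(2) gives $\mu_L(\phi^1_H)=\Cal(H)$, and Theorem~\ref{th:sphere} is proved.

\section{Hydrodynamic length and failure of monotonicity}\label{sec:compare}

This section contains the proof of Theorem~\ref{th:compare}. We denote by $J$ the complex structure of the metric, and we write $V=V_J$ and $\rho=\rho_V$.

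\subsection{The $L^2$ bound} We may assume that $H$ is normalized. Let $e$ be an orthonormal frame of $V$. At time $t$, the space $U^t_HV$ has a basis of the form $u_a=e_a+n_a$ with $n_a\in V^\perp$, and $|h(n_a,n_a)|<1$. The forms $e_a$ are closed, so the last term of~\eqref{for:cartan} is orthogonal to them. Hence
$$\frac d{dt}\log\langle U^t_He,e\rangle=2\pi ik\sum_{a=1}^ph(u_a,H_te_a).$$
The Poincar\'e inequality bounds $|h(e_a,H_te_a)|$ by a constant times $\|dH_t\|_{L^2}$. As in~\eqref{for:neg}, we write $n_a=\nabla f_a+\beta_a$ with $\beta_a$ of type $(0,1)$ and $2\pi k\|f_a\|^2_{L^2}<1$. By~\eqref{for:stokes}, we have
$$|h(n_a,H_te_a)|=|h(\nabla f_a,H_te_a)|=\left|\int_\Sigma\overline{f_a}\,dH_t\wedge e_a\right|,$$
which is also bounded by a constant times $\|dH_t\|_{L^2}$. Thus $|\rho(H)|\leq C\int_0^1\|X_t\|_{L^2}dt$, where $C$ depends only on $L$ and on the metric.

The $m$-th power of the class of $(\phi^t_H)$ in $\tHam(\Sigma)$ is represented by a concatenation of $m$ isotopies, each of the same length as $(\phi^t_H)$. So the same bound holds for $\orho(H)$, which proves Theorem~\ref{th:compare}(1).

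\subsection{Twists in thin annuli} For $W\in\X$, we denote by $\|\cdot\|_W$ the norm on $Z$ defined by $h$ on $W$ and by $-h$ on $W^\perp$. Equivalently, $\|\alpha\|_W^2=2h(\pi_W\alpha,\pi_W\alpha)-h(\alpha,\alpha)$, where $\pi_W$ is the orthogonal projection on $W$. The form $h$ is bounded for this norm. Hence all the projections $\pi_{W'}$ are bounded, and all these norms are equivalent.

We cover $\Sigma$ by the interiors of smooth closed discs $D_1,\ldots,D_r$ of area less than $1/k$. Near $\partial D_j$, we use the coordinates~\eqref{for:model}, with $x\leq0$ on $D_j$. For small $\delta>0$, let $H_{j,\delta}\geq0$ be an autonomous Hamiltonian that equals $1/k$ on $D_j$ and vanishes outside $D_j\cup\{0\leq x\leq\delta\}$. We set $K_\delta=H_{1,\delta}\#\cdots\#H_{r,\delta}$.

\begin{lemma}\label{lem:thin}
We have $\zeta_L(K_\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
We denote by $S_{j,\delta}$ the operator $U^1_{H}$ for $H=H_{j,\delta}$.

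\sskip

\noindent{\em Step 1: the operators $S_{j,\delta}$ converge pointwise to the identity.} We fix a closed disc $D'_j$ of area less than $1/k$ whose interior contains $D_j$. Let $W_j\in\X$ be a space of forms vanishing on $D_j'$. For small $\delta$, the operator $S_{j,\delta}$ fixes $W_j$, so it is an isometry for $\|\cdot\|_{W_j}$.

Let $\alpha\in Z$. We apply Lemma~\ref{lem:cut} along $\partial D_j$, with $\chi$ equal to $1$ near $[0,\delta]$ and supported in $[-2\delta,2\delta]$. The lift of the time-one map is the identity outside the annulus $\{0\leq x\leq\delta\}$. Indeed, over $D_j$ it is the multiplication by $\exp(2\pi ik/k)=1$. The form $\alpha-\alpha_\chi$ vanishes near this annulus, so it is fixed by $S_{j,\delta}$. The form $\alpha_\chi$ is supported in $D'_j$, so it lies in $W_j^\perp$. Therefore
$$\|S_{j,\delta}\alpha-\alpha\|^2_{W_j}\leq4\|\alpha_\chi\|^2_{W_j}=8\pi k\int\chi^2|f|^2\omega=O(\delta),$$
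because $f$ does not depend on $\delta$.

\sskip

\noindent{\em Step 2: conclusion.} The operators $S_{j,\delta}$ are uniformly bounded for $\|\cdot\|_V$. So any fixed product of them converges pointwise to the identity. For such products, the right-hand side of~\eqref{for:defect} tends to $0$. Thus, for each $m\geq1$, we have
$$\rho\big(K_\delta^{\#m}\big)-\sum_{j=1}^r\rho\big(H_{j,\delta}^{\#m}\big)\ \underset{\delta\to0}{\longrightarrow}\ 0 .$$
By Theorem~\ref{th:main}(2), we have $\orho(H_{j,\delta})=0$. As $|\rho-\orho|\leq p/4$, it follows that
$$\limsup_{\delta\to0}\,m\,|\orho(K_\delta)|\leq(r+1)\,p/4 .$$
The integer $m$ is arbitrary, so the lemma follows.
\end{proof}

Suppose now that $\zeta_L$ is monotone. Let $F_1,\ldots,F_r$ be a partition of unity with $F_j$ supported in $D_j$. The Hamiltonian $F^s=(sF_1)\#\cdots\#(sF_r)$ equals $s+O(s^2)$ uniformly. We fix $s\in\,]0,1/k]$ such that $F^s\geq s/2$. Then $\zeta_L(F^s)\geq\zeta_L(s/2)=s/2$.

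We choose non-negative functions $\tau_1(t),\ldots,\tau_r(t)$ of integral $1$, whose supports are disjoint intervals of $[0,1]$ in decreasing order. The Hamiltonian $\sum\tau_j\,sF_j$ has the same time-one map and the same value of $\Cal$ as $F^s$, hence the same value of $\zeta_L$. Likewise, $\zeta_L(\sum\tau_jH_{j,\delta})=\zeta_L(K_\delta)$. Since $sF_j\leq H_{j,\delta}$, monotonicity gives $\zeta_L(K_\delta)\geq s/2$ for all small $\delta$. This contradicts Lemma~\ref{lem:thin}, and proves Theorem~\ref{th:compare}(2).

\section{Limit of the Gambaudo--Ghys quasimorphisms}\label{sec:flat}

In this last section, $\Sigma$ is the round sphere with its complex structure $J$, and $L$ has degree $k\geq2$, so $p=k-1$. We assume that $n\geq4k$. To prove Theorem~\ref{th:flat}, we first show that the cocycles converge, and then use that $\tHam(S^2)$ is perfect.

\subsection{Cohomology of punctured spheres} Let $\Conf_n$ be the space of $n$-tuples of distinct points of $S^2$, with the probability measure $dx$ induced by $\omega$. For $x\in\Conf_n$, let $L_x$ be the flat unitary line bundle on $S^2\setminus x$ with holonomy $e^{2\pi ik/n}$ around each point. We set $Z_x=H^1(S^2\setminus x,L_x)$, and we recall the following results from~\cite[\S2]{DM}.
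\begin{enumerate}
\item The space $Z_x$ coincides with the cohomology with compact support. The form $i\int\alpha\wedge\overline\beta$ makes it a Hermitian space of index $p$. We denote by $\X_x$ the set of its positive definite subspaces of dimension $p$.
\item For a complex structure $J'$ on $S^2$, the classes of square-integrable holomorphic $1$-forms with values in $L_x$ form an element $V_{x,J'}$ of $\X_x$.
\end{enumerate}
The pairing of $\alpha\in V_{x,J'}$ with $\beta\in V_{x,J''}$ is again given by the integral. Indeed, at distance $r$ from a puncture, both forms are $O(r^{-k/n})$ and $\alpha$ has a primitive that is $O(r^{1-k/n})$. So no boundary term appears when we replace $\alpha$ by a representative with compact support.

An orientation-preserving diffeomorphism $\psi$ induces an isometry $Z_x\to Z_{\psi(x)}$, defined up to a scalar. It maps $V_{x,J'}$ to $V_{\psi(x),\psi_*J'}$. In particular, if we fix a base point $x^0$, then $\Gamma_n$ acts on $\X_{x^0}$ and preserves $c$.

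The real cohomology of $\Gamma_n$ vanishes in positive degrees. Indeed, the stabilizer of a marked point has finite index and is the quotient of the braid group $B_{n-1}$ by its center, while $B_{n-1}$ has the real cohomology of a circle~\cite{Arn}, which restricts isomorphically to the center. So, given $W\in\X_{x^0}$, there is a unique function $\sigma\colon\Gamma_n\to\RR$ such that
\begin{equation}\label{for:sigma}
\sigma(\gamma)+\sigma(\gamma')-\sigma(\gamma\gamma')=c(W,\gamma W,\gamma\gamma'W).
\end{equation}
Its homogenization $\overline\sigma$ is the rotation number mentioned in the introduction.

We choose a measurable family of orientation-preserving diffeomorphisms $g_x$ with $g_x(x^0)=x$. We denote by $\gamma(\phi,x)\in\Gamma_n$ the class of $g_{\phi(x)}^{-1}\,\phi\,g_x$. We require the word length of $\gamma(\phi,x)$ to be integrable in $x$ for each $\phi\in\Ham(S^2)$. This holds for the usual choices, in which points are pushed along short paths~\cite{GG1,BS}. Then we set
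\begin{equation}
\mathcal G_{n,k}(\phi)\coloneqq\lim_{m\to\infty}\frac1m\int_{\Conf_n}\overline\sigma\big(\gamma(\phi^m,x)\big)\,dx .
\end{equation}

\begin{lemma}\label{lem:R}
The function $\mathcal G_{n,k}$ is the homogenization of a function $R_n$ on $\Ham(S^2)$ such that
\begin{equation}\label{for:R}
R_n(\phi)+R_n(\psi)-R_n(\phi\psi)=\int_{\Conf_n}c\big(V_{x,J},V_{x,\phi_*J},V_{x,(\phi\psi)_*J}\big)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For $A,B\in\X_{x^0}$ and $\gamma\in\Gamma_n$, we set
$$\sigma(A,\gamma,B)=\sigma(\gamma)+c(A,\gamma B,\gamma W)+c(A,\gamma W,W).$$
As $c$ is an alternating cocycle, the last two terms add up to the sum of $c(W,\cdot,\cdot)$ over the oriented sides of the quadrilateral $(A,\gamma B,\gamma W,W)$. Together with~\eqref{for:sigma} and the invariance of $c$, this gives
$$\sigma(A,\gamma,B)+\sigma(B,\gamma',B')-\sigma(A,\gamma\gamma',B')=c(A,\gamma B,\gamma\gamma'B').$$
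We put $W_x=g_x^{-1}V_{x,J}$ and
$$R_n(\phi)=\int_{\Conf_n}\sigma\big(W_{\phi(x)},\gamma(\phi,x),W_x\big)\,dx .$$
The integrand is within $3p/4$ of $\overline\sigma(\gamma(\phi,x))$. We have $\gamma(\phi\psi,x)=\gamma(\phi,\psi(x))\gamma(\psi,x)$, and $dx$ is invariant. Hence the left-hand side of~\eqref{for:R} is the integral of
$$c\big(W_{\phi\psi(x)},\,\gamma(\phi,\psi(x))W_{\psi(x)},\,\gamma(\phi\psi,x)W_x\big).$$
We apply $g_y$ to the three arguments, with $y=\phi\psi(x)$, and we integrate over $y$ to get~\eqref{for:R}.
\end{proof}

\subsection{Equidistribution of the cone points}

\begin{proposition}\label{pr:limit}
Let $\psi_0,\psi_1,\psi_2\in\Ham(S^2)$, and let $J_a=(\psi_a)_*J$. Then
$$\lim_{n\to\infty}\int_{\Conf_n}c(V_{x,J_0},V_{x,J_1},V_{x,J_2})\,dx=c(V_{J_0},V_{J_1},V_{J_2}).$$
\end{proposition}

\begin{proof}
\noindent{\em Step 1: a model for $L_x$.} We embed the round sphere in $\RR^3$. For $y\in S^2$ and $a\in\{0,1,2\}$, we set
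$$G^a_y(z)=\log|\psi_a^{-1}(y)-\psi_a^{-1}(z)|,\qquad\eta^a_y=*_a\,dG^a_y,$$
where $*_a$ is the Hodge star of $J_a$. Since $\psi_a$ preserves $\omega$, we have $d\eta^a_y=2\pi(\delta_y-\omega)$, and $\int G^a_y(z)\,\omega(y)$ does not depend on $z$.

The form $\eta^a_y-\eta^0_y$ is closed on $S^2\setminus\{y\}$. We denote by $\vartheta^a_y$ its primitive that vanishes at $-y$. Uniformly in $y$, we have $|\eta^a_y(z)|=O(|y-z|^{-1})$, and thus $|\vartheta^a_y(z)|=O\big(1+\big|\log|y-z|\big|\big)$. In particular, the identity $d\vartheta^a_y=\eta_y^a-\eta_y^0$ holds on the whole sphere in the sense of distributions.

For $x\in\Conf_n$, the connection
$$\nabla^x=\nabla-i\,\frac kn\sum_{j=1}^n\eta^0_{x_j}$$
on $L$ is unitary and flat outside $x$, with holonomy $e^{2\pi ik/n}$ around each point. We use it as a model for $L_x$. We set
$$M^a_x=\exp\bigg(-\frac kn\sum_{j=1}^n\big(G^a_{x_j}+i\,\vartheta^a_{x_j}\big)\bigg).$$
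If $\alpha\in V_{J_a}$, then
$$d_{\nabla^x}(M_x^a\alpha)=-\frac kn\,M^a_x\sum_{j=1}^n\big(dG^a_{x_j}+i*_adG^a_{x_j}\big)\wedge\alpha=0,$$
because both factors of each product have type $(1,0)$ for $J_a$. The form $M^a_x\alpha$ is square-integrable. Comparing dimensions, we obtain $V_{x,J_a}=M^a_x\,V_{J_a}$.

\sskip

\noindent{\em Step 2: the law of large numbers.} Let $x_1,x_2,\ldots$ be independent random points with law $\omega$, and let $x=(x_1,\ldots,x_n)$. For each $z$, the number $M^a_x(z)$ converges almost surely to $e^{-k\kappa_a(z)}$, where
$$\kappa_a(z)=\int_{S^2}\big(G^a_y(z)+i\,\vartheta_y^a(z)\big)\,\omega(y).$$
The average of $G^a_y$ over $y$ is constant, so the average of $\eta^a_y$ vanishes. Hence $d\kappa_a=0$ in the sense of distributions, and $\kappa_a$ is almost everywhere equal to a constant. Moreover, since $4k/n\leq1$, Jensen's inequality gives
$$\mathbb E\,|M^a_x(z)|^4=\left(\int e^{-4kG^a_y(z)/n}\,\omega(y)\right)^n\leq\left(\int e^{-G^a_y(z)}\,\omega(y)\right)^{4k}.$$
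The right-hand side is finite and independent of $n$ and $z$. By uniform integrability, $\mathbb E\,\|M^a_x-e^{-k\kappa_a}\|^2_{L^2}$ tends to $0$.

Let $e^a$ be a frame of $V_{J_a}$. Multiplying it by $e^{k\kappa_a}M^a_x$ gives a frame of $V_{x,J_a}$. The Gram matrices of these three frames converge in probability to those of $e^0,e^1,e^2$. The proposition follows, as $c$ is a bounded continuous function of the Gram matrices by Lemma~\ref{lem:cocycle}.
\end{proof}

\subsection{From cocycles to quasimorphisms} We consider $\rho=\rho_{V_J}$ and $R_n$ as functions on $\tHam(S^2)$, and we set $E_n=R_n-\rho$. By~\eqref{for:defect},~\eqref{for:R} and Proposition~\ref{pr:limit}, we have
$$E_n(a)+E_n(b)-E_n(ab)\ \underset{n\to\infty}{\longrightarrow}\ 0$$
for all $a,b\in\tHam(S^2)$. Thus $a\mapsto(E_n(a))_n$ is a homomorphism to the abelian group of real sequences modulo those that tend to $0$. The group $\tHam(S^2)$ is perfect~\cite{Ban}, so $E_n(a)\to0$ for every $a$.

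Both $R_n$ and $\rho$ have defect at most $p/4$. If $a$ is a lift of $\phi$, then for all $m\geq1$ we have
$$|\mathcal G_{n,k}(\phi)-\orho(a)|\leq\frac{|E_n(a^m)|}m+\frac p{2m}.$$
We let $n$, and then $m$, go to infinity. Since $\orho(a)=-k(k-1)\mu_L(\phi)$ by~\eqref{for:def}, this proves Theorem~\ref{th:flat}.

\end{document}
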